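# Weighted Minimum 3-Cut in Nearly-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The minimum 3-cut problem asks for the cheapest way to break a weighted graph into three parts. Breaking it into two parts takes nearly-linear time [Karger, STOC'96], but no such bound was known for three. On a graph with $n$ vertices and $m$ edges, the best running times were $\tilde O(mn)$ [Levine, SODA'00] and, very recently, $\tilde O(n^2)$ [Vaughn, 2026].

We give a randomized algorithm that finds an *exact* minimum 3-cut in $\tilde O(m+n)$ time, which is optimal up to polylogarithmic factors. As a consequence, a minimum $k$-cut of a connected graph can be found in $\tilde O(mn^{k-3})$ time for every fixed $k\ge 3$. Our main tool is a data structure that searches 2-respecting cuts after a batch of edge deletions, in time nearly linear in the size of the batch. It is built from the path-counting and path-partitioning ideas that Dory, Efron, Mukhopadhyay and Nanongkai [STOC'21] introduced for distributed min-cut.

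## 1 Introduction

**Minimum 3-cut.** A *$k$-cut* of an undirected weighted graph is a partition of its vertices into $k$ nonempty *sides*. Its *value* is the total weight of the edges joining different sides. For $k=2$, Karger [Kar00] finds a cut of minimum value in $O(m\log^3 n)$ time. This paper concerns the next case, $k=3$. Throughout, weights are integers in $\{1,\dots,W\}$, and $\tilde O$ hides factors polynomial in $\log(nW)$.

**Previous works.** Goldschmidt and Hochbaum [GH94] showed that minimum $k$-cut is polynomial for every fixed $k$. Faster algorithms came from random contraction [KS96, GHLL22] and from tree packing [Tho08, CQX20]. A separate line of work studied small $k$ through the structure of near-minimum cuts [BG97, NI00, Lev00, KWY02], and led to Levine's $\tilde O(mn)$ bound for $k=3$. Chekuri, Quanrud and Xu [CQX20, Section 4] suggested extending Karger's fast search of tree cuts to 3-cuts.

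In 2026, Li and Vaughn [LV26] obtained $\tilde O(mn^{k-2})$ time for every fixed $k$. Vaughn [Vau26] then obtained $\tilde O(n^2)$ time for $k=3$, and $\tilde O(n^{k-1})$ time in general. On sparse graphs, all these bounds for 3-cut are at least quadratic in the input size.

| Reference | Type | Time for minimum 3-cut |
|---|---|---|
| [KS96] | randomized | $\tilde O(n^4)$ |
| [BG97, NI00, CQX20] | deterministic | $\tilde O(mn^3)$ |
| [GHLL22] | randomized | $\tilde O(n^3)$ |
| [Lev00, LV26] | randomized | $\tilde O(mn)$ |
| [Vau26] | randomized or deterministic | $\tilde O(n^2)$ |
| Here | randomized | $\tilde O(m)$ |

*Table 1: Exact algorithms for connected weighted graphs.*

**Our results.** We determine the randomized complexity of minimum 3-cut up to polylogarithmic factors.

**Theorem 1.1.** *A minimum 3-cut of a weighted graph can be found with high probability in $\tilde O(m+n)$ time.*

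Removing one side at a time, as in [LV26, Vau26], extends this to larger $k$. The resulting bound is below $n^{k-1}$ whenever $m\le n^{2-\Omega(1)}$.

**Corollary 1.2.** *For every fixed $k\ge3$, a minimum $k$-cut of a weighted graph can be found with high probability in $\tilde O((m+n)n^{k-3})$ time.*

The proof of Theorem 1.1 has three ingredients.

- *Localization lemma:* After some easier cases are excluded, the graph breaks into pieces of total size $\tilde O(m)$. In one of them, the desired 3-cut has a single vertex $v$ as a side. What remains is to find a minimum cut of that piece with $v$ deleted.
- *Contraction trick:* One random spanning tree, chosen without knowing $v$, crosses this cut at most twice with constant probability. The tree is obtained using the random out-contractions of Ghaffari, Nowicki and Thorup [GNT20].
- *Deletion oracle:* After nearly-linear preprocessing, the relevant cuts of that tree can be searched with any edge set $F$ deleted, in $\tilde O(|F|+1)$ time. We can therefore afford to try every $v$.

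The oracle rests on the central idea of Dory, Efron, Mukhopadhyay and Nanongkai [DEMN21]: an entire tree path needs to be compared with only polylogarithmically many other paths, and each comparison splits into nearly disjoint parts. Their work in turn builds on [MN20]. They use the idea to limit congestion in a network. We use it to precompute all comparisons that a future deletion can require.

The closest algorithm for 3-cut is that of [Vau26]. It also separates optima by their number of light sides, and completes a unique light side using 2-respecting cuts. Our gain comes from making the cost of each candidate side proportional to its number of edges in a piece.

## 2 Overview of the algorithm

### 2.1 Basic notation: Cover values

Let $T$ be a rooted tree on the vertices of a graph, and let $T[u,v]$ be its path from $u$ to $v$. A graph edge $uv$ *covers* the edges of $T[u,v]$. Write $\mathsf{Cov}(e)$ for the total weight of the edges covering $e$, and $\mathsf{Cov}(e,f)$ for the weight of those covering both $e$ and $f$.

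Each nonempty set $Y$ of tree edges defines a unique 2-cut whose crossing tree edges are $Y$. A graph edge crosses this cut exactly when it covers an odd number of edges of $Y$. The cut *2-respects* $T$ if $|Y|\le2$. The cut defined by $\{e\}$ has value $\mathsf{Cov}(e)$, and the one defined by $\{e,f\}$ has value

$$\mathsf{Cut}(e,f)=\mathsf{Cov}(e)+\mathsf{Cov}(f)-2\,\mathsf{Cov}(e,f).\tag{1}$$

We say that $e$ is *interested* in $f\neq e$ if $\mathsf{Cov}(e,f)\ge \mathsf{Cov}(e)/3$. Interest is always measured before any edges are deleted.

### 2.2 Simple example: Two paths

Suppose $T$ consists of two paths joined at the root, and we want to cut one edge from each. The values $\mathsf{Cut}(e,f)$ form a Monge matrix. Now delete a set $F$ of graph edges. Their endpoints divide each path into $O(|F|)$ blocks, and on each pair of blocks the matrix changes by a constant.

The new minimum on a pair of blocks therefore follows from one query to the old matrix. These block minima form a Monge matrix again, so only $O(|F|)$ of them need to be evaluated.

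A general tree has too many pairs of paths to preprocess or search in this way. The interesting path counting lemma reduces the number of partners of each block to $\tilde O(1)$.

### 2.3 The algorithm for general graphs

By binary search, it suffices to find a 3-cut of value at most a given $L$. Call a 2-cut *light* if its value is at most $2L/3$. The boundaries of the three sides sum to at most $2L$, so some side is light.

Two crossing light cuts already give a solution. Otherwise the light cuts form a tree, and a solution with two light sides corresponds to a pair of its edges. If there is no such solution, we split the graph along all light cuts. In each resulting piece, a light cut can only separate a single vertex. We try each vertex using the oracle.

**Organization.** Sections 3 and 4 collect basic tools. Sections 5 and 6 prove the counting and partitioning lemmas, and Section 7 builds the oracle from them. Section 8 reduces 3-cut to the oracle, and Section 9 states the full algorithm. Corollary 1.2 is proved in Appendix A.

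## 3 Preliminaries

### 3.1 Notation and assumptions

A *cut* is a 2-cut, and we name it by either of its sides. For a vertex set $S$, let $\partial S$ be the set of edges leaving $S$, and let $\delta(S)=w(\partial S)$. For disjoint sets $X,Y$, let $w(X,Y)$ be the weight between them. Two cuts *cross* if all four intersections of their sides are nonempty. The minimum cut value of a graph $H$ is $\lambda(H)$.

The input has no parallel edges, but auxiliary graphs may have them. Contraction discards loops. Logarithmic factors and failure probabilities always refer to the original input, even when we work on a smaller graph. "With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ for any desired constant $c$.

### 3.2 Minimum cuts and tree packing

**Theorem 3.1** ([Kar00]). *A minimum cut of a connected weighted graph can be found w.h.p. in $\tilde O(m)$ time.*

**Theorem 3.2** ([CQ17]; see [CQX20, Sections 2 and 3]). *Fix $\varepsilon>0$. Given a connected weighted graph $H$ with $m$ edges, in $\tilde O(m)$ time one can sample a spanning tree that contains each edge $g$ with probability at most $(2+\varepsilon)w(g)/\lambda(H)$.*

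The tree is drawn from the nearly maximum fractional tree packing computed in [CQ17]. By the Tutte–Nash-Williams theorem, a maximum packing has value at least $\lambda(H)/2$.

With $\varepsilon=1/10$, a cut of value at most $\frac43\lambda(H)$ contains at most $2.8$ tree edges in expectation. Markov's inequality gives the following.

**Corollary 3.3.** *Each cut of value at most $\frac43\lambda(H)$ 2-respects the sampled tree with probability at least $1/15$.*

## 4 Tree decompositions

### 4.1 Heavy paths and highways

For a tree edge $e$, let $e^\downarrow$ be the set of vertices below it. Each non-leaf vertex selects a child with a largest subtree as its *heavy child*. This partitions the tree edges into *heavy paths*: the path containing $e$ continues with the edge from the lower endpoint of $e$ to its heavy child. Every tree path shares edges with $O(\log n)$ heavy paths [ST83].

Number the vertices in preorder, visiting heavy children first, and give each edge the number of its lower endpoint. Then every heavy path is an interval of edges, and every $e^\downarrow$ is an interval of vertices.

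Split each heavy path into halves recursively, down to single edges. We call all subpaths arising in this recursion *highways*. Each edge lies on $O(\log n)$ highways, and every subpath of a heavy path is a disjoint union of $O(\log n)$ highways.

A highway $I$ with top edge $a$ and bottom edge $b$ partitions the vertices into

$$\mathrm{Up}(I)=V\setminus a^\downarrow,\qquad \mathrm{In}(I)=a^\downarrow\setminus b^\downarrow,\qquad \mathrm{Down}(I)=b^\downarrow .$$

A tree edge not on $I$ has both endpoints in one of these sets. It *hangs from* $I$ if that set is $\mathrm{In}(I)$, and it is *external* to $I$ otherwise. The hanging edges form one interval, because their lower endpoints are the vertices of $a^\downarrow$ that follow $b^\downarrow$ in preorder.

### 4.2 Aligned paths and arms

Two edge-disjoint tree paths are *aligned* if some tree path contains both. The *projection* of a vertex onto a tree path is the nearest vertex of that path. A graph edge covers exactly the part of a path that lies between the projections of its endpoints.

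Let $P$ and $Q$ be tree paths. If they meet, remove their common edges from $Q$ and split $Q$ at the intersection. Otherwise, split $Q$ at its vertex nearest to $P$. This leaves at most two subpaths, the *arms of $Q$ relative to $P$*.

All vertices of an arm have the same projection onto $P$, called the *foot* of the arm. The arm is aligned with each of the two parts into which its foot divides $P$. Conversely, any subpath of $Q$ aligned with $P$ lies in an arm whose foot is an end of $P$.

### 4.3 Basic queries

**Lemma 4.1.** *Consider a tree on $n$ vertices and $m$ graph edges with weights of any sign. For $\kappa\in\{1,2\}$, let*
$$M(e,f)=\mathsf{Cov}(e)+\mathsf{Cov}(f)-\kappa\,\mathsf{Cov}(e,f).$$
*After $\tilde O(m+n)$ preprocessing, we can:*

1. *(range sum) find the weight between two disjoint vertex intervals in $\tilde O(1)$ time;*
2. *(row query) given $e$ and an interval of edges, find an $f$ in the interval minimizing $M(e,f)$, with its value, in $\tilde O(1)$ time;*
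3. *list the $K$ smallest entries $M(e,f)$ with $e<f$ in $\tilde O(n+K)$ time.*

*Proof.* Part 1 is a two-dimensional range tree on the graph edges.

For part 2 we use the sweep of [Kar00], in the form given in [BLS20]. A graph edge covers $O(\log n)$ intervals of tree edges. Its contribution to $M$ thus consists of additions on $O(\log^2n)$ rectangles. Sweep through the rows, keeping the current row in a segment tree that supports range addition and range minimum. Each rectangle causes two updates. Path copying [DSST89] preserves the version belonging to every row.

For part 3, keep a heap of row intervals keyed by their minima, starting with $\{f:f>e\}$ for each $e$. Repeatedly extract the smallest entry and reinsert the two intervals on either side of it. ∎

Any value $\mathsf{Cov}(e)$ or $\mathsf{Cut}(e,f)$ can also be obtained from $O(1)$ range sums. Once the vertices are numbered, the range tree for an edge set $F$ takes only $\tilde O(|F|+1)$ time to build.

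## 5 Finding and bounding interesting paths

In Sections 5–7, $H$ is a connected graph with $m$ edges and positive integer weights, and $T$ is a rooted spanning tree of $H$. The next lemma adapts the doubling argument of [DEMN21] so that it can be applied to all highways in advance.

**Lemma 5.1** (Interesting path counting lemma). *In $\tilde O(m)$ total time we can compute, for every highway $I$, a set $\mathrm{Int}(I)$ of $O(\log n\log(nW))$ heavy paths with the following property. If some $e\in I$ is interested in an edge $f$ external to $I$, then $f$ lies on a path of $\mathrm{Int}(I)$.*

*Proof.* We choose $O(\log(nW))$ *witness* vertices so that every such $f$ lies on the path from the root to a witness. Then $\mathrm{Int}(I)$ consists of the heavy paths used by these root paths. The top vertex of $I$ is one witness, and it accounts for all edges above $I$.

*Other edges in $\mathrm{Up}(I)$.* For $e\in I$, let $U_e$ be the set of graph edges between $e^\downarrow$ and $\mathrm{Up}(I)$. These sets grow as $e$ moves up $I$. Group the edges with $U_e\ne\emptyset$ by $\lfloor\log_2 w(U_e)\rfloor$. There are $O(\log(nW))$ groups.

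For each group, take its highest edge $e^*$ and let $\mu=w(U_{e^*})$. Place the weight of each edge of $U_{e^*}$ on its endpoint in $\mathrm{Up}(I)$. For $j=1,\dots,6$, choose as a witness the first vertex in preorder at which the accumulated weight reaches $j\mu/6$. Every vertex interval carrying weight at least $\mu/6$ contains one of these witnesses.

Suppose $e$ is interested in an edge $f$ that lies in $\mathrm{Up}(I)$ but is not above $I$. Then $f^\downarrow\subseteq \mathrm{Up}(I)$. Every graph edge covering both $e$ and $f$ belongs to $U_e$ and has an endpoint in $f^\downarrow$. Since $\mathsf{Cov}(e)>0$, such edges exist, so $e$ belongs to a group. For this group $U_e\subseteq U_{e^*}$, so $f^\downarrow$ carries weight at least

$$\mathsf{Cov}(e,f)\ \ge\ \mathsf{Cov}(e)/3\ \ge\ w(U_e)/3\ \ge\ \mu/6 .$$

Hence $f^\downarrow$ contains a witness.

*Edges in $\mathrm{Down}(I)$.* Let $D_e$ be the set of graph edges between $\mathrm{Down}(I)$ and $V\setminus e^\downarrow$. These sets grow as $e$ moves down. Repeat the construction with $D_e$, taking the lowest edge of each group and placing weights on endpoints in $\mathrm{Down}(I)$. For $f$ in $\mathrm{Down}(I)$, every graph edge covering $e$ and $f$ belongs to $D_e$ and has an endpoint in $f^\downarrow$. The same inequalities apply.

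*Time.* Each of $w(U_e)$ and $w(D_e)$ takes $O(1)$ range sums, and each witness takes a binary search over range sums. The total length of all highways is $\tilde O(m)$. ∎

## 6 Monotonicity and partitioning

### 6.1 Monotonicity

A matrix $A$ is *Monge* if $A[i,j]+A[i',j']\le A[i,j']+A[i',j]$ whenever $i<i'$ and $j<j'$. The minimum entry of an $a\times b$ Monge matrix can be found with $O(a+b)$ operations and entry evaluations [AKMSW87]. The following property is from [MN20].

**Claim 6.1.** *Let $P=(e_1,e_2,\dots)$ and $Q=(f_1,f_2,\dots)$ be aligned paths, each ordered by increasing distance from the other. For any nonnegative edge weights, the matrix $\mathsf{Cut}(e_i,f_j)$ is Monge.*

*Proof.* Let $i<i'$ and $j<j'$. A graph edge that covers either of the pairs $\{e_i,f_{j'}\}$ and $\{e_{i'},f_j\}$ also covers $\{e_i,f_j\}$. If it covers both pairs, it covers $\{e_{i'},f_{j'}\}$ as well. Hence

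$$\mathsf{Cov}(e_i,f_j)+\mathsf{Cov}(e_{i'},f_{j'})\ge \mathsf{Cov}(e_i,f_{j'})+\mathsf{Cov}(e_{i'},f_j),$$

and the claim follows from (1). ∎

### 6.2 Partitioning

We now store a partition like that of [DEMN21] for every highway and each of its partners. The way we query it follows the submatrix data structure of Kaplan, Mozes, Nussbaum and Sharir [KMNS17].

**Lemma 6.2** (Path-partitioning lemma). *After $\tilde O(m)$ preprocessing, the following block query takes $\tilde O(1)$ time. Given a highway $I$, a path $Q\in\mathrm{Int}(I)$, and a subpath $J\subseteq Q$ aligned with $I$, return a pair $(e,f)\in I\times J$ minimizing $\mathsf{Cut}(e,f)$.*

*Proof.* Fix $I$, a path $Q\in \mathrm{Int}(I)$, and an arm $R$ of $Q$ relative to $I$ whose foot is an end of $I$. Every query path $J$ lies in such an arm. Order $I$ and $R$ as in Claim 6.1.

We partition $R$ into at most $|I|$ intervals. Each interval has an *owner* $e\in I$ that minimizes $\mathsf{Cut}(\cdot,f)$ for every $f$ in the interval. To construct the partition, insert $e_1,e_2,\dots$ in order.

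For $i<i'$, the difference $\mathsf{Cut}(e_{i'},f_j)-\mathsf{Cut}(e_i,f_j)$ is nonincreasing in $j$. So the new edge is strictly better than all earlier edges on a suffix of $R$, possibly empty. Find that suffix by binary search, comparing the new edge with the current owner at each probe. Remove or shorten the intervals meeting the suffix, and assign it to the new edge. Each insertion creates at most one interval, so the construction takes $\tilde O(|I|)$ time.

Use one row query per interval to find its best pair, and store the results in a range-minimum structure. A query path $J$ consists of consecutive whole intervals and at most two partial ones. One range-minimum query and two row queries answer it.

The total preprocessing time is $\sum_I\tilde O(|I|\cdot|\mathrm{Int}(I)|)=\tilde O(m)$. ∎

## 7 Finding 2-respecting cuts after deletions

Let $s\ne t$ be vertices. A cut is *$(s,t)$-admissible* if it is defined either by one edge $e\in T[s,t]$, or by two edges $e\in T[s,t]$ and $f\notin T[s,t]$ such that $e$ is interested in $f$.

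**Theorem 7.1** (Deletion oracle). *After $\tilde O(m)$ deterministic preprocessing of $H$ and $T$, the following query takes $\tilde O(|F|+1)$ time. Given $F\subseteq E(H)$ and vertices $s\ne t$, return a 2-respecting cut that separates $s$ from $t$, together with its value in $H-F$. This value is at most the value in $H-F$ of every $(s,t)$-admissible cut.*

The cut is returned as one or two tree edges. Deleting $F$ means setting its weights to zero, so $T$ does not change.

*Proof.* Build the structures of Lemmas 4.1, 5.1 and 6.2. In addition, store for each highway $I$ its *best local cut*. This is the cheapest cut of $H$ defined by one edge of $I$ and at most one edge hanging from $I$. The hanging edges form an interval, so it takes $O(|I|)$ row queries and range sums to find.

Consider a query, and let $P=T[s,t]$. Write $\mathsf{Cut}_F$ for cut values in $H-F$. Build a range tree for $F$, so that the weight that $F$ contributes to any 2-respecting cut can be found in $\tilde O(1)$ time. Call the endpoints of $F$ *terminals*.

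**Row blocks.** Split $P$ at the projections of the terminals and wherever it changes heavy paths. Decompose the resulting subpaths into highways, which we call *row blocks*. There are $\tilde O(|F|+1)$ of them.

For a row block $I$, the set $\mathrm{In}(I)$ contains no terminal. Thus each edge of $F$ covers all or none of $I$, and covers no edge hanging from $I$. Deleting $F$ therefore lowers all local cuts of $I$ by the same amount. Record the best local cut of $I$ with its new value.

**Column blocks.** Let $\mathcal Q$ be the union of $\mathrm{Int}(I)$ over the row blocks $I$. For each $Q\in\mathcal Q$, take its arms relative to $P$, and split them at the projections of the terminals onto $Q$. We call the resulting subpaths *column blocks*. Each edge of $F$ covers all or none of a column block.

A terminal projects to the top of $Q$ unless its root path uses an edge of $Q$. We can thus list all other projections by walking up $O(\log n)$ heavy paths from each terminal. There are $O(|\mathcal Q|+|F|\log n)=\tilde O(|F|+1)$ column blocks in total.

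**Comparing blocks.** Fix an arm $R$ of some $Q\in\mathcal Q$, with foot $p$, and fix $P'\in\{T[s,p],T[p,t]\}$. Form a matrix $A$ as follows. Its rows are the row blocks $I\subseteq P'$ with $Q\in\mathrm{Int}(I)$, and its columns are the column blocks of $R$. Order both by distance from $p$, and set

$$A[I,J]=\min_{e\in I,\ f\in J}\mathsf{Cut}_F(e,f).$$

The paths $I$ and $J$ are aligned, and $\mathsf{Cut}-\mathsf{Cut}_F$ is constant on $I\times J$. One block query therefore gives this entry and a pair attaining it.

The matrix $A$ is Monge. Indeed, let $I<I'$ and $J<J'$, and let $(e,f')$ and $(e',f)$ attain $A[I,J']$ and $A[I',J]$. Claim 6.1, applied to $P'$ and $R$ with the weights of $H-F$, gives

$$A[I,J]+A[I',J']\le \mathsf{Cut}_F(e,f)+\mathsf{Cut}_F(e',f')\le A[I,J']+A[I',J].$$

Find and record the minimum of every nonempty such matrix. A row block $I$ occurs in at most $2|\mathrm{Int}(I)|$ matrices, and a column block occurs in at most two. After grouping the pairs $(I,Q)$ by $Q$, all searches together take $\tilde O(|F|+1)$ time.

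**Correctness.** Return the cheapest recorded cut. Every recorded cut has exactly one tree edge on $P$, so it separates $s$ from $t$.

Take any admissible cut, and let $I$ be the row block containing its edge $e$. If the second edge $f$ is absent or hangs from $I$, the local cut recorded for $I$ is at least as good. Otherwise $f$ is external to $I$, and by Lemma 5.1 it lies on some $Q\in\mathrm{Int}(I)$.

Since $f\notin P$, it lies on an arm of $Q$. The foot of that arm is not an inner vertex of $I$, for then $f$ would hang from $I$. So $I$ lies on one side of the foot, and the pair $(e,f)$ is included in an entry of one of our matrices. ∎

## 8 Finding a 3-cut of given value

Let $G=(V,E,w)$ be connected, with $n\ge3$. Fix $L>0$ and put $\theta=2L/3$. A 3-cut is *good* if its value is at most $L$. A cut, or either of its sides, is *light* if its value is at most $\theta$. Every good 3-cut has a light side.

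### 8.1 Refinements of a minimum cut

Compute a minimum cut $S_0$. If it is not light, there is no good 3-cut. Otherwise, compute minimum cuts inside $G[S_0]$ and $G[V\setminus S_0]$, skipping a side with one vertex. This gives the cheapest 3-cut that refines $S_0$. If that 3-cut is good, we are done. So from now on we assume:

> **(A1)** The cut $S_0$ is light, and no good 3-cut refines it.

**Claim 8.1.** *Every cut $Y$ other than $S_0$ satisfies $w(\partial Y\cup\partial S_0)>L$. In particular, $\delta(Y)>L/2$.*

*Proof.* The cut $Y$ splits a side of $S_0$. This gives a 3-cut that refines $S_0$ and uses only edges of $\partial Y\cup\partial S_0$. By (A1), its value exceeds $L$. The second statement follows because $\delta(S_0)\le\delta(Y)$. ∎

### 8.2 Listing the light cuts

The next observation is standard in work on 3-cuts (see [NI00, Lev00]).

**Claim 8.2.** *Two crossing light cuts yield a good 3-cut in $O(m)$ time.*

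*Proof.* Call the cuts $X$ and $Y$, and consider the four intersections of their sides. Let $a$ be the weight crossing exactly one of the cuts, and $b$ the weight crossing both. Then $a+2b=\delta(X)+\delta(Y)\le2\theta$.

The weight $a$ is divided among four pairs of adjacent intersections. Merging the heaviest such pair leaves a 3-cut of value at most $\frac34a+b\le\frac32\theta=L$. ∎

Fix a vertex $r$, and represent each cut by its side avoiding $r$. A family of cuts has no crossing pair exactly when these sets are *laminar*, that is, pairwise nested or disjoint.

**Lemma 8.3.** *In $\tilde O(m)$ time we can w.h.p. either find a good 3-cut, or conclude that no two light cuts cross and construct the inclusion tree of all light cuts.*

*Proof.* **Sampling trees.** Choose $g\in\partial S_0$ with probability proportional to its weight. Sample a tree of the contracted graph $G/g$ by Theorem 3.2, and add $g$ to obtain a spanning tree of $G$. Claim 8.1 implies $\lambda(G/g)>L/2$.

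Let $Y$ be a light cut other than $S_0$. By Claim 8.1, $w(\partial S_0\setminus\partial Y)>L-\theta=\theta/2$. Thus $Y$ survives the contraction with probability at least $1/2$. Its value is at most $\frac43\lambda(G/g)$, so it 2-respects the tree with probability at least $1/30$.

A tree has at most $n^2$ two-respecting cuts, so there are $O(n^2)$ light cuts. Hence w.h.p. each of them, except perhaps $S_0$, 2-respects one of $O(\log n)$ independently sampled trees. Root these trees at $r$.

**Listing.** For each tree, list its light 2-respecting cuts using Lemma 4.1, stopping if $2n$ are found. Add $S_0$ to the list. A laminar family of nonempty sets has fewer than $2n$ members. So either the list contains a crossing pair, or w.h.p. it contains every light cut.

Each listed set is a union of at most two intervals in one of $O(\log n)$ vertex orders. These are the preorders of the trees and one extra order for $S_0$. Give each vertex a random string of $\Theta(\log n)$ bits, and let the *fingerprint* of a set be the XOR of its strings. Prefix XORs give the fingerprint of any listed set in $\tilde O(1)$ time.

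**Building the tree.** Process the sets by nondecreasing size. Maintain a partition of $V$ into *classes*, initially singletons. Store a fingerprint and a representative vertex for each class. Keep the representatives in one search tree per vertex order.

To process $S$, enumerate the representatives in $S$, and let $S'$ be the union of their classes. Test whether $S=S'$ by fingerprints. By a union bound, all tests are correct w.h.p.

- If $S=S'$, merge these classes, and record $S$ above them unless it has already been recorded.
- If $S\neq S'$, some class $Z$ meets both $S$ and its complement. This class is an earlier listed set, so $|Z|\le|S|$ and therefore $S\not\subseteq Z$. Neither set contains $r$, so they cross. Find $Z$ by a linear scan, and apply Claim 8.2.

If the second case never occurs, the family is laminar and we have built its inclusion tree. All but one of the representatives enumerated in a successful step are deleted. The total time for these steps is therefore $\tilde O(n)$. ∎

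We may now assume:

> **(A2)** No two light cuts cross.

Let $\mathcal T$ be their inclusion tree, with an additional root node $V$. Place each vertex of $G$ at the smallest node containing it. The edges of $\mathcal T$ then correspond bijectively to the light cuts.

### 8.3 Two light sides

Regard each edge of $G$ as joining the nodes of $\mathcal T$ at which its endpoints are placed. Two distinct edges $e,f$ of $\mathcal T$ represent distinct noncrossing cuts. They divide $V$ into three nonempty sets, and this 3-cut has value

$$\mathsf{Cov}(e)+\mathsf{Cov}(f)-\mathsf{Cov}(e,f).$$

Every 3-cut with at least two light sides arises in this way. Lemma 4.1 with $\kappa=1$ finds the best pair in $\tilde O(m)$ time. If this does not give a good 3-cut, we may assume:

> **(A3)** Every good 3-cut has exactly one light side.

### 8.4 Exactly one light side

Let $x$ be a node of $\mathcal T$. For each tree edge incident to $x$, the vertices placed beyond that edge form a *branch* of $x$. The *piece* $H_x$ is obtained from $G$ by contracting every branch of $x$ to a single vertex. Cuts and 3-cuts of a piece lift to $G$ with the same values.

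A light cut whose tree edge is not incident to $x$ splits a branch of $x$. Consequently, **every light cut of a piece has a single vertex as one of its sides.**

**Claim 8.4.** *After merging some parallel edges, the pieces have $O(m\log n)$ edges in total. They can be built in $\tilde O(m)$ time.*

*Proof.* A graph edge appears in $H_x$ exactly when its path in $\mathcal T$ contains $x$. Call this appearance *straight* if the path uses both the parent edge $e$ and the heavy child edge $f$ of $x$. All straight appearances at $x$ are parallel. Replace them, if there are any, by one edge of weight $\mathsf{Cov}(e,f)$.

Every other appearance is at an end of the path or at a node where it changes heavy paths. Each graph edge has $O(\log n)$ of these, and we list them explicitly. ∎

**Lemma 8.5** (Localization lemma). *Assume (A2) and (A3). If $G$ has a good 3-cut, then so does some piece.*

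*Proof.* Choose a good 3-cut $(A,B,C)$ whose light side $A$ has as many vertices as possible. Subject to this, choose it to have minimum value. We claim that every light set $S\subsetneq V\setminus A$ lies inside $B$ or inside $C$.

Suppose instead that $B_1=S\cap B$ and $C_1=S\cap C$ are both nonempty. Put $B_2=B\setminus S$ and $C_2=C\setminus S$. At least one of these two sets is nonempty.

*Case 1: both are nonempty.* The 3-cut $(V\setminus S,B_1,C_1)$ has a light side larger than $A$, so it is not good. Its value is $\delta(S)+w(B_1,C_1)$, and hence

$$w(B_1,C_1)>L-\theta=\theta/2.$$

On the other hand, $w(B_1,B_2)+w(C_1,C_2)\le\delta(S)\le\theta$. By symmetry, assume $w(B_1,B_2)\le\theta/2$. Moving $B_1$ into $C$ then gives a strictly cheaper 3-cut $(A,B_2,C\cup B_1)$, a contradiction.

*Case 2: one is empty, say $B_2$.* By (A3), $B$ is not light. Therefore

$$w(B,C_1)+w(B,V\setminus S)=\delta(B)>\delta(S)\ge w(C_1,C_2)+w(B,V\setminus S).$$

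Moving $C_1$ into $B$ gives a strictly cheaper 3-cut $(A,S,C_2)$, again a contradiction.

This proves the claim. Now take the edge of $\mathcal T$ that represents $A$, and let $x$ be its endpoint on the side away from $A$. One branch of $x$ is $A$. Every other branch is a light proper subset of $V\setminus A$, so it lies inside $B$ or $C$. Hence $(A,B,C)$ survives in $H_x$. ∎

### 8.5 Solving one piece

A *trial* on a piece $H$ with at least three vertices consists of the following steps. Incident edges are always sampled independently, with probability proportional to weight.

1. Each vertex $u$ with $\delta(u)\le\theta$ chooses an incident edge. Contract all chosen edges to obtain $H'$. If $H'$ has one vertex, end the trial.
2. Sample a tree of $H'$ by Theorem 3.2. Add a spanning forest of the chosen edges to obtain a spanning tree $T$ of $H$.
3. Build the deletion oracle for $H$ and $T$.
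4. For each vertex $v$, sample two incident edges $vs$ and $vt$. If $s\ne t$, query the oracle with $(\partial\{v\},s,t)$.

A cut $X$ returned for $v$ separates $s$ from $t$. Making $v$ a side of its own therefore produces a 3-cut. Its value is $\delta(v)$ plus the value reported by the oracle. The trial returns the cheapest of these 3-cuts. The deleted sets have total size $2|E(H)|$, so a trial takes $\tilde O(|E(H)|)$ time.

**Lemma 8.6.** *Assume (A1)–(A3). If $H$ has a good 3-cut, then a trial finds one with probability bounded below by an absolute positive constant.*

*Proof.* Take a minimum 3-cut of $H$. It has exactly one light side. The complement of that side has at least two vertices, so the side is a single vertex $v$. Name the other sides $B$ and $C$, with $\theta<\delta(B)\le\delta(C)$.

By (A1), the cut $\{v\}$ does not lift to $S_0$. So Claim 8.1 gives $\delta(v)>L/2$. Since $\delta(v)+\delta(B)+\delta(C)\le2L$, we have

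$$\delta(B)\le 3L/4=9\theta/8.\tag{2}$$

Also, $w(B,C)\le L-\delta(v)<L/2$. Subtracting this from $\delta(B)$ and $\delta(C)$ gives

$$w(v,C)\ \ge\ w(v,B)\ >\ \theta-L/2\ =\ \theta/4\ \ge\ \delta(v)/4.\tag{3}$$

**The cut $B$ survives the contraction.** For a light vertex $u$, let $p_u$ be the probability that it chooses an edge of $\partial B$. By (3), $p_v\le1/2$.

A light vertex $u\ne v$ is not alone in its side, since $B$ and $C$ are not light. Moving it to either other side gives a 3-cut, which cannot be cheaper. So at least a third of its incident weight stays in its own side, and $p_u\le2/3$.

By Claim 8.1, at most one vertex of $H$ has weighted degree at most $L/2$. Together with (2), this gives

$$\sum_u p_u\le\frac23+\frac{2\delta(B)}{L/2}<4.$$

For $0\le p\le2/3$, concavity of the logarithm gives $1-p\ge3^{-3p/2}$. Thus with probability at least $3^{-6}$ no chosen edge lies in $\partial B$. Condition on any such outcome.

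**The cut $B$ 2-respects $T$.** Every light cut of $H$ isolates a vertex, and that vertex has been merged with a neighbor. So $\lambda(H')>\theta$. By (2) and Corollary 3.3, the cut $B$ 2-respects $T$ with probability at least $1/15$.

Independently, (3) shows that the samples for $v$ satisfy $s\in B$ and $t\in C$ with probability at least $1/16$. Condition on both events.

**The cut $B$ is admissible.** By parity, exactly one tree edge $e$ of $\partial B$ lies on $T[s,t]$. If it is the only tree edge of $\partial B$, we are done. Suppose there is a second one, $f$.

A tree edge of cover value at most $\theta$ defines a light cut, so it is the only tree edge at some light vertex. That vertex is incident to the forest of chosen edges, so the tree edge is a chosen edge. Neither $e$ nor $f$ was chosen. Hence $\mathsf{Cov}(e)>\theta$ and $\mathsf{Cov}(f)>\theta$. By (1) and (2),

$$2\,\mathsf{Cov}(e,f)=\mathsf{Cov}(e)+\mathsf{Cov}(f)-\delta(B)\ \ge\ \mathsf{Cov}(e)-\frac\theta8\ \ge\ \frac78\,\mathsf{Cov}(e).$$

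So $e$ is interested in $f$, and $B$ is $(s,t)$-admissible.

Once the edges at $v$ are deleted, the cut $B$ has value $w(B,C)$. By Theorem 7.1, the trial finds a 3-cut of value at most $\delta(v)+w(B,C)\le L$. The success probability is at least $3^{-6}/240$. ∎

## 9 The minimum 3-cut algorithm

> **Algorithm 1: Schematic algorithm for a given bound $L$**
>
> **Input:** A connected weighted graph $G$ and $L>0$.
>
> **Output:** A 3-cut of value at most $L$, or "none". The algorithm stops as soon as it finds such a 3-cut.
>
> 1. Compute a minimum cut $S_0$. If it is not light, return "none". Otherwise test its cheapest refinement. *(Section 8.1)*
> 2. List the light cuts. If two cross, return the resulting 3-cut. Otherwise build $\mathcal T$. *(Lemma 8.3)*
> 3. Test the cheapest 3-cut defined by two edges of $\mathcal T$. *(Section 8.3)*
> 4. Construct the pieces. *(Claim 8.4)*
> 5. Run $\Theta(\log n)$ trials on each piece with at least three vertices. *(Lemma 8.6)*
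> 6. Return "none".

*Proof of Theorem 1.1.* If $G$ has at least three components, the optimum is zero. If it has two, every 3-cut splits a component, and Theorem 3.1 solves the problem. So assume that $G$ is connected.

Steps 1–4 take $\tilde O(m)$ time. Step 5 does too, because the pieces have total size $\tilde O(m)$. The value of the returned 3-cut can be checked in $O(m)$ time.

Suppose a good 3-cut exists and Steps 1–3 do not find one. Then w.h.p. (A1)–(A3) hold and $\mathcal T$ represents all light cuts. By Lemma 8.5, some piece has a good 3-cut. By Lemma 8.6, Step 5 finds one w.h.p.

The optimum is an integer between $1$ and $mW$. Binary search finds it, together with a 3-cut attaining it, in $O(\log(nW))$ calls to Algorithm 1. Repeating each call $O(\log(nW))$ times makes all answers correct w.h.p. ∎

## A Reduction from $k$-cut to 3-cut

The method of this appendix follows [LV26, Vau26]. We include a proof to check that the reduction preserves the dependence on $m$. Let $\lambda_k$ be the minimum $k$-cut value. For fixed $k$ and a connected graph, we use two known bounds:

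- There are $O(n^{2k-2})$ minimum $k$-cuts [KS96].
- At most $K=k^{O(k)}n$ cuts have value strictly below $2\lambda_k/k$ [GHLL22, Extremal Theorem].

*Proof of Corollary 1.2.* We use induction on $k$, with Theorem 1.1 as the base case. Let $k\ge4$. If $G$ has at least $k$ components, the optimum is zero. Otherwise, multiply all weights by $k$ and connect the components by at most $k-2$ unit edges. Every new optimum is an old optimum, so we may assume that $G$ is connected.

**Breaking ties.** Replace each weight $w(g)$ by $(mR+1)w(g)+\rho(g)$. Here the $\rho(g)$ are independent and uniform in $\{1,\dots,R\}$, and $R=n^{2k+c}$. Again, every new optimum is an old optimum.

Two sides of a $k$-cut have different boundary edge sets, since $G$ is connected and $k\ge3$. Their new boundary weights therefore agree with probability at most $1/R$. By a union bound over the old optima, w.h.p. a new optimum has a side $A$ whose boundary is strictly below average:

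$$\delta(A)<2\lambda_k/k .$$

The other sides form a minimum $(k-1)$-cut of $G-A$.

**A tree for $A$.** Starting from the partition $\{V\}$, perform $k-1$ splits, each time using the cheapest cut inside a current part. The costs sum to at least $\lambda_k$. Take the partition just before the most expensive split. It has at most $k-1$ parts, and each part with at least two vertices has minimum cut value at least $\lambda_k/(k-1)$. Hence $A$ splits at most one part.

Sample a tree in each part by Theorem 3.2 with $\varepsilon=1/k$. The expected number of sampled edges in $\partial A$ is at most

$$\Bigl(2+\frac1k\Bigr)\frac{2(k-1)}k<4-\frac2k .$$

With probability at least $1/(2k)$, there are at most three. Join the sampled trees into one tree using at most $k-2$ arbitrary *joining edges*.

**Listing candidates.** Enumerate the $O(n)$ sets $Y$ that consist of some joining edges and at most one other tree edge. For each $Y$, negate the weights of the graph edges crossing the cut defined by $Y$. The value of the cut defined by $Y\mathbin{\triangle}\{e,f\}$ then equals the value for $Y$ plus $\mathsf{Cut}(e,f)$ under these signed weights. Here the empty set has value zero.

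By Lemma 4.1, we can list $Y$ and the $K+1$ cheapest sets $Y\mathbin{\triangle}\{e,f\}$ in $\tilde O(m)$ time. Over all $Y$, discard duplicates and the empty set, and keep the $K$ cheapest cuts. At most $K$ cuts have value at most $\delta(A)$. So $A$ is kept whenever at most three sampled edges cross it.

After $O(\log n)$ repetitions, we have spent $\tilde O(mn)$ time and obtained $\tilde O(n)$ cuts that w.h.p. include $A$. For each side $S$ of each of them, with $|V\setminus S|\ge k-1$, compute a minimum $(k-1)$-cut of $G-S$ and add $S$ as a side. The cheapest result is a minimum $k$-cut. The total time is

$$\tilde O(mn)+\tilde O(n)\cdot\tilde O(mn^{k-4})=\tilde O(mn^{k-3}).\qquad ∎$$
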